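\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}

\newcommand{\CC}{\mathbb C}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\MM}{\mathcal M}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\YY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\ovl}{\overline}

\begin{document}

\title[The Mating Theorem]{The space of cubic Newton maps is a mating}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the parameter space of cubic Newton maps arises from a family of cubic polynomials by mating with the lamination of the double basilica, and that each cubic Newton map is a mating with this lamination or a capture. This proves a conjecture of Tan Lei from 1997, in a form that does not depend on local connectivity of the Mandelbrot set.
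\end{abstract}

\maketitle

\section{Introduction}

Newton's method for a cubic polynomial with simple roots is a rational map with three fixed critical points and one free critical point. These maps form a one-dimensional family whose bifurcation picture appears to be sewn together from two polynomial pictures. One is the connectedness locus of the family $f_a(z)=z^3+az^2$. The other is the filled Julia set of the \emph{double basilica} $g(z)=z^3+\frac32z$.

Tan Lei \cite{Ta} explained this for postcritically finite maps: every such Newton map is a mating of some $f_a$ with $g$, or a capture. She conjectured that a fundamental domain of the Newton family is homeomorphic to the space obtained by gluing a part of the $a$-plane to a part of the filled Julia set $K(g)$ along external rays (we follow the formulation in \cite{AR}).

Aspenberg and Roesch \cite{AR} took a first step. They constructed the matings for parameters on the boundary of the central hyperbolic component, and for parameters with locally connected Julia set in the copies of the Mandelbrot set $\MM$ attached to that component. The boundaries of hyperbolic components in the two families are described in \cite{R1} and \cite{RWY}; the latter paper also settles another conjecture from \cite{Ta}, on Head's angle. To our knowledge, the existence of the remaining matings and their continuous dependence on $a$ were open.

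Gluing along all rays requires that the parameter rays land continuously, and we shall see that this is equivalent to local connectivity of $\MM$ (MLC). Dudko \cite{D2} met this obstacle in Wittner's conjecture on quadratic rational maps with a superattracting two-cycle. He removed it by \emph{mating with a lamination}: the lamination is drawn in the escape locus, and its leaves are collapsed. We use his formulation. It agrees with the classical one whenever the rays land continuously.

The rays of $g$ that land together are those at angles $0$ and $1/2$, and those at the two ends of a \emph{middle third}
\[
\left[\frac{3k+1}{2\cdot3^n},\frac{3k+2}{2\cdot 3^n}\right],\qquad n\ge1,\ k\in\mathbb Z .
\]
We call two such angles \emph{paired}. If the free critical value of $f_a$ escapes, let $x$ be its external angle and $2\pi y$ its potential. In the closed first quadrant, the parameter rays $x=0$ and $x=1/2$ land at $3/2$ and $2i$. Together with $[0,3/2]$ and $[0,2i]$ they bound a Jordan domain $W\subset\Chat$ in that quadrant. Let $X$ be the set of $a\in\ovl W$ for which $K(f_a)$ is connected. A \emph{leaf} is the closure in $\ovl W$ of a semicircle, in the coordinates $(x,y)$, over a middle third in $[0,1/2]$.

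Let $N_\lambda$ be the Newton map with roots $r_1=\lambda-\frac12$, $r_2=-\lambda-\frac12$, $r_3=1$, and put
\[
\Omega=\{\lambda:\ \operatorname{Im}\lambda>0,\ |\lambda-\tfrac12|<1,\ |\lambda+\tfrac12|<1\}.
\]
This is a fundamental domain: every cubic Newton map is conjugate to some $N_\lambda$ with $\lambda\in\ovl\Omega\sm\{0\}$, and repetitions occur only on the boundary \cite{Ta,RWY}.

\begin{maintheorem}
There is a continuous surjection $\mu\colon\ovl W\to\ovl\Omega$ with the following properties.
\begin{enumerate}
\item Two distinct points have the same image if and only if they lie on one leaf. Thus $\ovl\Omega$ is homeomorphic to $\ovl W$ with all leaves collapsed.
\item We have $\mu(2i)=0$. For every other $a\in X$ there is a continuous semiconjugacy $\varphi$ from $f_a|K(f_a)$ to $N_{\mu(a)}$, conformal in the interior, whose image is the complement of the basins of $r_2$ and $r_3$. Its identifications are exactly those generated by landing points of paired rays. If $K(f_a)$ is locally connected, then $N_{\mu(a)}$ is a conformal mating of $f_a$ and $g$.
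\item The complement of $\mu(X)$ consists of the captures, that is, of the maps whose free critical point is attracted to $r_2$ or $r_3$.
\end{enumerate}
\end{maintheorem}

The method comes from the work of Dudko and Schleicher \cite{DS} on limbs of $\MM$. One first finds a map between combinatorial models and then lifts it:
\[
\begin{array}{ccc}
\ovl W&\stackrel{\mu}{\longrightarrow}&\ovl\Omega\\
\downarrow&&\downarrow\\
W_{comb}&\longrightarrow&\Omega_{comb}.
\end{array}
\]
Here the vertical arrows collapse the fibers of a parapuzzle. Each fiber is a point or a copy of $\MM$, and on the copies the lift is dictated by straightening. What has to be proved is continuity when a copy is approached from outside. The same scheme is followed in \cite{D2}.

Three ingredients make it work here. The two families have puzzles that obey a common subdivision rule. The parameter graphs stay away from the point where the Newton maps degenerate. Finally, combinatorics locates a point near a copy up to bounded hyperbolic distance. This estimate takes over the role that the Decoration Theorem \cite{D1} has in \cite{DS,D2}, and it applies in the dynamical planes as well.

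\subsection*{Outline of the paper}
Section~\ref{sec:families} collects known facts on the two families. Section~\ref{sec:addresses} introduces addresses and identifies the two parapuzzles. Section~\ref{sec:fibers} describes the fibers, and Section~\ref{sec:cells} contains the estimate near a copy. The Main Theorem is proved in Section~\ref{sec:proof}. In Section~\ref{sec:rays} we return to gluing along all rays.

\section{The two families}
\label{sec:families}

We treat both families at once. We write $\Lambda$ for $W$ or $\Omega$, $F=F_t$ for the map with parameter $t$, $c$ for its free critical point, and $v=F(c)$. Angles are measured in full turns.

\subsubsection*{Polynomials}
The \emph{marked points} of $f_a$ are $0$ and $\infty$, with rays $R_1(\theta)$ and $R_\infty(\theta)$ respectively. Let $\Gamma_0$ be the closure of $R_1(0)\cup R_\infty(0)\cup R_\infty(1/2)$. On $\partial W$ we distinguish the \emph{centers} $0$ and $\infty$, the point $t_*=3/2$, and the \emph{cusp} $2i$.

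\subsubsection*{Newton maps}
The marked points of $N_\lambda$ are the roots $r_j$, with rays $R_j(\theta)$. Let $\Gamma_0$ be the closure of $R_1(0)\cup R_2(0)\cup R_3(0)$. On $\partial\Omega$ the centers are $1/2$ and $-1/2$, we put $t_*=i\sqrt3/2$, and the cusp is $0$.

\medskip
By \emph{the basins} we mean the basins of the marked points. Let $\UU$ be the set of parameters in $\ovl\Lambda$, other than the cusp, for which $v$ lies in the basins; we include $a=\infty$. For the facts (F1)--(F3) below, see \cite{M1,R1} for polynomials and \cite{Ta,R2,RWY} for Newton maps.

\begin{itemize}
\item[(F1)] For $t\in\Lambda\cup\{t_*\}$ the three rays in $\Gamma_0$ are smooth and land at repelling fixed points, so $\Gamma_0$ moves holomorphically near $t$. For $f_a$ the first two land together and the third lands elsewhere. For $N_\lambda$ all three land at $\infty$. If $t\in\Lambda$, then $v\notin\Gamma_0$; if $t=t_*$, then $v$ is one of the landing points.
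\end{itemize}

We regard complementary domains of graphs as polygons, by adding their prime ends. In both families $\Chat\sm\Gamma_0$ is then a hexagon. It has three \emph{corners} at marked points, of \emph{types} $1,2,3$ in positive order, and between them three \emph{vertices} $x_{12},x_{23},x_{31}$ at repelling fixed points. For $N_\lambda$ the corner $j$ is at $r_j$. For $f_a$ the corner $1$ is at $0$, and the corners $2$ and $3$ are at $\infty$, with the angles $(0,1/2)$ and $(1/2,1)$. The two spheres are thus different gluings of one hexagon, in the spirit of Timorin's regluing \cite{Ti}.

The \emph{sector} of a corner is the union of the smooth gradient lines of the potential that issue from it into the polygon. Let $S_1,S_2,S_3$ be the sectors of the hexagon.

\begin{itemize}
\item[(F2)] For $j=1,2$ the set $\{t\in\Lambda:v\in S_j\}$ is a component of $\UU\cap\Lambda$. The B\"ottcher coordinate of $v$ maps it conformally onto the unit disc slit along $[0,1)$, or onto $\{|w|>1,\ \operatorname{Im}w>0\}$ in the case of the escape locus. The centers and boundary rays of these two components lie in $\UU$, and they make up $\partial\Lambda$ except for $t_*$ and the cusp. On any other component, $v$ is not in an immediate basin, and the B\"ottcher coordinate of its first iterate in an immediate basin is a conformal map onto the disc.
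\item[(F3)] For $t\in\Lambda$ the ray $R_1(1/2)$ lands together with $R_\infty(1/3)$ if $F=f_a$, and with $R_2(1/2)$ if $F=N_\lambda$.
\end{itemize}

We use two standard facts on holomorphic motions. A motion over a disc extends to a motion $H_t$ of the sphere \cite{Sl}. If $w(t)$ is holomorphic, then $t\mapsto H_t^{-1}(w(t))$ is constant or locally quasiregular, with dilatation at $t$ bounded by that of $H_t$; see \cite{DH,R3}.

\section{Addresses}
\label{sec:addresses}

Put $\Gamma_n=F^{-n}(\Gamma_0)$. The components of its complement are the \emph{faces} of depth $n$. They are polygons, since a face contains at most one critical value of $F$. Their corners, types and vertices are pulled back from the hexagon. We also call the points of $\Gamma_n$ in the Julia set vertices.

Let $t\in\Lambda$. By (F3), $\Gamma_1$ contains a \emph{chord} joining the corners $1$ and $2$ of the hexagon. The rest of $\Gamma_1\sm\Gamma_0$ consists of slits. For $f_a$ these are $R_\infty(1/6)$, $R_\infty(5/6)$, and $R_\infty(2/3)$ continued by an internal ray to $-a$. For $N_\lambda$, let $r_j'$ be the other preimage of $r_j$. Then $\Gamma_1\sm\Gamma_0$ consists of two tripods centered at the finite poles, one with ends $r_1,r_2,r_3'$ and one with ends $r_3,r_1',r_2'$.

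Walk around the hexagon in the positive direction, following each slit. In both families the corners are replaced according to the rule
\begin{equation}
\label{eq:rule}
1\longrightarrow 1\,|\,1,\qquad 2\longrightarrow 2\,3\,|\,2,\qquad 3\longrightarrow 3\,1\,2\,3,
\end{equation}
where the bars mark the ends of the chord. The face $D_1$ at $x_{12}$ maps univalently onto the hexagon. The other face $D_2$ contains $c$ and maps with degree two.

If $v\notin\Gamma_n$, this picture lifts under $F^n$. So each face of depth $n$ is subdivided according to (\ref{eq:rule}), with disjoint chords matching its corners of type $1$ to those of type $2$. We call the corners on the right of (\ref{eq:rule}) the \emph{children} of the corner on the left. The \emph{address} of a corner records its ancestor of depth $0$ and which child is taken at each step. The map $F$ acts on addresses in the same way in both families: it sends a corner of depth $1$ to the corner of its type, and it preserves the order of children.

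The \emph{list} of a face is the cyclic sequence of the addresses of its corners. The lists of all faces of depth at most $n$ form the \emph{pattern} of depth $n$.

\begin{lemma}
\label{lem:pattern}
Suppose $v\notin\Gamma_n$. The pattern of depth $n$ and the list of the face of depth $n$ containing $v$ determine the pattern of depth $n+1$, in the same way in both families.
\end{lemma}

\begin{proof}
We must find the chords in a face $Q$ of depth $n\ge1$, knowing those in $F(Q)$. This is immediate if $F|Q$ is univalent. Otherwise $F|Q$ is a double cover branched over $v$. The side of a chord that does not contain $v$ lifts univalently. Hence the lifted chords join the ends of the two lifts of the boundary arc on that side.
\end{proof}

In the parameter plane put $\GG_n=\partial\Lambda\cup\{t\in\Lambda:v\in\Gamma_n\}$.

\begin{lemma}
\label{lem:boundary}
The set $\GG_n\cap\Lambda$ accumulates on $\partial\Lambda$ at most at the two centers.
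\end{lemma}

\begin{proof}
On the boundary rays this follows from (F2). For $t$ near $t_*$ the points $v,\dots,F^n(v)$ are near a repelling fixed point, where $\Gamma_1$ coincides with $\Gamma_0$. So $v\in\Gamma_n$ would imply $v\in\Gamma_0$.

Suppose that $t_k\in\GG_n\cap\Lambda$ tend to the cusp. We pass to a limit of invariant rays; compare \cite{PZ}. The limit map $F_\infty$ is either $f_{2i}$, with a fixed point $q$ of multiplier $1$, or a quadratic map with a fixed point $q=-1/2$ of multiplier $1/2$. Convergence is locally uniform off $q$. In both cases $c$ is the only critical point attracted to $q$. A Fatou or Koenigs coordinate maps a forward invariant domain $\Pi$, with $c\in\partial\Pi$, onto a half-plane or a disc. Put $v_i=F_\infty^{i+1}(c)$.

For large $k$ the point $F^n_{t_k}(v)$ lies on a fixed ray, which we may take independent of $k$. Let $d\in\{2,3\}$ be the local degree at its marked point. The potential $\rho_k$ of $F_{t_k}^n(v)$ tends to $0$. This follows from continuity of the potential or, if the ray belongs to one of the colliding roots, from the Koebe theorem, since $v_n\ne q$. Let $\zeta_k(s)$ be the point with logarithmic B\"ottcher coordinate $\rho_ks$, with angles measured from the ray.

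If $c$ lies in this immediate basin, then the angle of $v$ is at least $d^{-n}$ away from that of the ray, because $v\in\Gamma_n\sm\Gamma_0$. The rays that meet an $i$th preimage of $v$ are then at least $d^{-n-i}$ away in angle, and they meet it at potential $\rho_kd^{-n-i}$. So in all cases the $\zeta_k$ are defined and univalent on domains that exhaust the right half-plane. They omit the marked points, so a subsequence converges to a map $\zeta$. Since $\zeta(1)=v_n\ne v_{n+1}=\zeta(d)$, this map is univalent; in the Newton case it omits $q$ by Hurwitz's theorem. We have $\zeta(ds)=F_\infty(\zeta(s))$. Thus $F_\infty$ is an automorphism of the image of $\zeta$, which therefore lies in the basin of $q$.

The curve $\gamma=\zeta(\mathbb R_+)$ projects to a simple closed curve in the cylinder or torus of grand orbits, passing through the class of $c$. This curve is isotopic to a closed geodesic, relative to that class. So for large $i$ the arc of $\gamma$ from $v_i$ to $v_{i+1}$ is homotopic to a lift of the geodesic in $\Pi$, by a homotopy that fixes the ends and otherwise avoids the grand orbit of $c$. Pull back this homotopy, each time by the branch that sends $v_{i+1}$ to $v_i$. We find successively that $v_{i-1},\dots,v_0,c$ lie on $\gamma$. This contradicts the injectivity of $F_\infty$ on the image of $\zeta$.
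\end{proof}

The components of $\Lambda\sm\GG_n$ are the \emph{parameter faces} of depth $n$. By (F2), the components of $\{t:F^n(v)\in S_j\}$ are sectors in components of $\UU$, parametrized by the B\"ottcher coordinate of $F^n(v)$. Their apexes are the corners of type $j$. The face $\Lambda$ has two corners, with addresses $1$ and $2$, and two vertices, $t_*$ and the cusp.

The gradient line from $v$ towards higher potential meets no precritical point, as potential increases along orbits. So for $t$ in a parameter sector, $v$ lies in a dynamical sector of the same depth, and this sector depends continuously on $t$.

\begin{proposition}
\label{prop:para}
The following holds for every $n$.
\begin{enumerate}
\item Each parameter face $\QQ$ of depth $n$ is a polygon, and $\GG_{n+1}$ subdivides it according to (\ref{eq:rule}). In particular, parameter corners have addresses, and no address occurs twice.
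\item If $t$ lies in the sector of $\QQ$ with address $s$, then $v$ lies in the sector with address $s$. The list of $\QQ$ is that of the face containing $v$, unless the cusp is a vertex of $\QQ$; then it is a string of consecutive entries of that list.
\item The same lists occur in $W$ and in $\Omega$. Parameters in faces of depth $n$ with the same list have the same pattern of depth $n+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that the faces of depth $n$ are polygons satisfying (2) and (3), as is the case for $n=0$. Extend the motion of $\Gamma_1$ over $\Lambda$ to a motion $H_t$ of the sphere, and put $u(t)=H_t^{-1}(F_t^n(v))$. By (F2), $u$ is not constant, so it is locally an orientation preserving branched covering. We have $\GG_{n+1}\sm\GG_n=u^{-1}(\Gamma_1\sm\Gamma_0)$. By Lemma~\ref{lem:boundary} and (F2), $u$ is proper on this set.

Let $\YY$ be a component of $\GG_{n+1}\cap\QQ$. It is a finite branched cover of a component $Y$ of $\Gamma_1\sm\Gamma_0$. The graph $\Gamma_{n+1}$ moves holomorphically over $\QQ$. Hence for all $t\in\YY$ the point $v$ lies on one and the same component $Y^*$ of $\Gamma_{n+1}\sm\Gamma_n$, and $F^n$ maps $Y^*$ homeomorphically to $Y$.

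Take an end of $Y$ at a corner, and let $s$ be the address of the corner at the corresponding end of $Y^*$. Any end of $\YY$ above it is a parameter ray of prescribed angle in a sector of $\QQ$. By (2) that sector has address $s$, so there is only one such ray. Therefore $\YY\to Y$ has degree one, and $\YY$ is a copy of $Y^*$ attached to the corners with the same addresses. Conversely, every parameter ray of such an angle belongs to some $\YY$.

This gives (1), with the same chords as in the face containing $v$. Statement (2) for depth $n+1$ follows; for a new corner at the tip of a slit, note that $v$ is near the tip of $Y^*$ when $t$ is near the corresponding tip of $\YY$. By (3), the chords agree in the two families. So the lists of depth $n+1$ agree, and Lemma~\ref{lem:pattern} completes the induction.
\end{proof}

\section{Fibers}
\label{sec:fibers}

Let $E_0$ be the union of the closed discs around the marked points that are bounded by the equipotentials of potential $2\pi$. Put $E_n=F^{-n}(E_0)$, and let $\EE_n$ be the set of parameters with $v\in E_n$, together with the centers. A \emph{piece} of depth $n$ is a face minus $E_n$ or $\EE_n$; it is a polygon whose corners have been cut off.

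When we study a single dynamical plane, we assume that
\begin{equation}
\label{eq:assume}
t\in\Lambda\cup\{t_*\},\quad\text{and $v$ is outside the basins or on some $\Gamma_n$.}
\end{equation}
If $v$ is in the basins, we shrink $E_0$ so that $v\in E_n$ implies $v\in\Gamma_n$. Then pieces are discs, and $F$ maps pieces of positive depth properly onto pieces.

In either plane, a \emph{nest} is a decreasing sequence of pieces, one of each depth. Its \emph{fiber} is the intersection of their closures. Fibers are continua, and they cover the complement of the basins, or of $\UU$. New edges never end at old vertices. So either all deep pieces of a nest share a vertex, or each of them compactly contains a later one. We speak of \emph{vertex nests} and \emph{strict nests}. We write $P_n(z)$ for the piece of depth $n$ containing $z$.

The results of this section are of Yoccoz type. For other puzzles, statements of this kind are in \cite{R1,R2,DrS}.

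\begin{lemma}
\label{lem:vertex}
For $t\in\Lambda$, the orbit of $v$ is not contained in $D_2$. Under (\ref{eq:assume}), the fiber of every dynamical vertex nest is a point.
\end{lemma}

\begin{proof}
Suppose the orbit stays in $D_2$. Then $v\notin S_1\cup S_2$, as otherwise its angle would eventually be pushed out of $D_2$. Let $C$ be the chord of the hexagon and $U_1$ its side containing $D_1$. Let $\psi$ be the inverse branch of $F$ on $U_1$ that takes the two sides at $x_{12}$ to $C$. Inductively put $U_{m+1}=U_1\cup C\cup\psi(U_m)$. This is the part of the hexagon cut off by $\psi^m(C)$. All its points eventually leave $D_2$, so it avoids $v$, and $\psi$ extends to it.

We obtain a holomorphic self-map $\psi$ of $\bigcup U_m\supset S_1\cup S_2$. On $S_1$ the orbits of $\psi$ stay at bounded hyperbolic distance from a fixed ray, and they tend to $x_{31}$. On $S_2$ they tend to $x_{23}$ for the same reason. By normality, the images of a path from $S_1$ to $S_2$ shrink to a point. They lie in the hexagon and join two different prime ends in the limit, which is impossible.

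For the second claim it suffices to treat the nest at a vertex $x$ of the hexagon. Let $Q_n$ be the face of depth $n$ at $x$. For large $n$ the map $F\colon Q_{n+1}\to Q_n$ is univalent. This is clear for $x=x_{12}$ and for $t=t_*$; in the other cases $v\notin Q_n$ by the first claim. Its inverse $\psi$ extends to a continuous self-map of the closed polygon $Q_n$. We have $\psi^k\to x$ near $x$, hence locally uniformly in the interior.

Let $w$ be a boundary point other than a corner. If some $\psi^k(w)$ is interior, then the convergence is uniform near $w$. Otherwise $\psi^k(w)=F^n(\psi^{k+n}(w))\in\Gamma_0$ for all $k$. These points run along a fixed ray to its repelling landing point. So $\psi^k$ converges to a constant uniformly near $w$, and the constant must be $x$. By compactness, the convergence is uniform on the closed piece.
\end{proof}

We call $F$ \emph{renormalizable} if $c$ lies in the fiber of a strict nest that is periodic under $F$.

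\begin{lemma}
\label{lem:yoccoz}
Let $z$ lie in the fiber of a strict nest. Suppose that $F$ is not renormalizable, or that the orbit of $z$ eventually avoids some piece $P_n(c)$. Then there are pieces $A'\Subset A$, of depths $m>n$, such that
\begin{equation}
\label{eq:sum}
\sum_{j:\ F^j(z)\in A'}\frac1{d_j}=\infty,\qquad d_j=\deg\bigl(F^j\colon P_{n+j}(z)\to A\bigr).
\end{equation}
In particular, the fiber of $z$ is a point.
\end{lemma}

\begin{proof}
Suppose first that for some $n$ the orbit of $z$ eventually avoids $P_n(c)$, or that there is no such piece. The limit set $\omega(z)$ is not contained in $\Gamma_0$, because $z$ is not mapped to a repelling fixed point. As $F(\omega(z))=\omega(z)$, there is $w\in\omega(z)\sm\Gamma_n$. Put $A=P_n(w)$. By Lemma~\ref{lem:vertex}, for large $m$ all pieces of depth $m$ with $w$ in their closure are compactly contained in $A$. One of them is visited infinitely often, and the $d_j$ are bounded.

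Next let $z=c$ visit every $P_k(c)$ infinitely often. Choose $k$ with $P_k(c)\Subset P_0(c)$, and a large $i$ with $F^i(c)\in P_k(c)$. Then $A=P_{k+i}(c)\Subset P_i(c)$. Since the nest is not periodic, all return times to $A$ exceed $k$ if $i$ is large. A return domain with time $j$ is compactly contained in a piece of depth $i+j$, hence in $A$. Let $A'$ be the return domain containing $c$.

The first return map to $A$ thus defines a puzzle with non-degenerate annuli and one simple critical point. Its critical tableau is recurrent and not periodic. By the tableau lemma of Branner--Hubbard and Yoccoz (\cite{BH}, \cite[\S1]{M2}), for every $l\ge1$ there are at least $2^{l-1}$ critical annuli that cover the annulus between $A$ and $A'$ with degree $2^l$ and without branching. This gives (\ref{eq:sum}).

Finally let $z$ visit every $P_k(c)$, and take $A,A'$ as for $c$. For each $j$ with $F^j(c)\in A'$, let $e_j$ be the first entry time of $z$ into $P_{m+j}(c)$. The map $F^{e_j}\colon P_{n+j+e_j}(z)\to P_{n+j}(c)$ can pass through $c$ only in its last $m-n$ steps, so its degree is at most $2^{m-n}$. The times $j+e_j$ are distinct, and (\ref{eq:sum}) follows.

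For each $j$ in (\ref{eq:sum}), the annulus between $P_{n+j}(z)$ and $P_{m+j}(z)$ has modulus at least $\mathrm{const}/d_j$. For $j$ in one residue class modulo $m-n$ these annuli are disjoint. By Gr\"otzsch's inequality the fiber is a point.
\end{proof}

\begin{proposition}
\label{prop:dynfibers}
If $F$ is not renormalizable, then all dynamical fibers are points. If it is renormalizable with period $p$, then $p\ge2$ and $F^p\colon P_{n+p}(v)\to P_n(v)$ is quadratic-like for large $n$. Its filled Julia set $K_*$ is the fiber of $v$, and every fiber that is never mapped to $K_*$ is a point.
\end{proposition}

\begin{proof}
The first claim follows from the two lemmas. In the periodic case, any $p$ consecutive points in the orbit of $v$ meet both $D_1$ and $D_2$, by Lemma~\ref{lem:vertex}. A piece of depth $p$ that touches $\Gamma_0$ has a vertex of the hexagon, so it stays in $D_1$ or in $D_2$ for $p$ steps. Hence $P_p(F^n(v))$ is compactly contained in the piece of depth $0$. Pulling back, $P_{n+p}(v)\Subset P_n(v)$. The degree is two for large $n$.

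It remains to consider a boundary point $z$ of a fiber that is never mapped to $K_*$ but visits all $P_k(c)$ infinitely often. Its orbit passes infinitely often through a fundamental annulus around $K_*$. So it has a limit point $w$ outside the cycle of $K_*$. There is a disc that avoids the postcritical set and compactly contains all pieces of some depth with $w$ in their closure: take a round disc if $w$ is a vertex, and a deep piece otherwise. Its univalent pullbacks surround the fiber with definite modulus. Their inner radii at $z$ tend to $0$, because $z$ is in the Julia set. Hence the fiber is a point.
\end{proof}

By Proposition~\ref{prop:para}, the nests in $W$ correspond to those in $\Omega$, and vertex nests correspond to vertex nests. All maps in the fibers of two corresponding strict nests have the same patterns and the same critical nest. We call these parameter nests \emph{periodic} if the maps are renormalizable.

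We recall the theorem of Douady and Hubbard \cite[Chapters II and IV]{DH} on an analytic family of quadratic-like maps over a disc. Any tubing defines a continuous straightening map $\chi$ from the disc to $\CC$. On the connectedness locus, $\chi$ does not depend on the tubing. If this locus is compact, and the critical point is fixed for exactly one parameter counted with multiplicity, then $\chi$ maps the locus homeomorphically onto $\MM$.

\begin{proposition}
\label{prop:parafibers}
Straightening maps the fiber of a periodic parameter nest homeomorphically onto $\MM$. All other parameter fibers are points.
\end{proposition}

\begin{proof}
Let $(\PP_n)$ be a vertex nest, and suppose its fiber contains a parameter that is not a vertex. This parameter lies in all $\PP_n$. By Proposition~\ref{prop:para}(2), $v$ lies in all pieces of a vertex nest, contrary to Lemma~\ref{lem:vertex}. So the fiber is countable and connected, hence a point.

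For a strict nest that is not periodic we use Shishikura's argument \cite{R3}. Apply Lemma~\ref{lem:yoccoz} to $z=v$ for a map in the fiber. The boundaries of $A$ and $A'$ move holomorphically over $\PP_m$; extend this to a motion $H_t$ of the sphere. For large $j$ in (\ref{eq:sum}), the map $t\mapsto H_t^{-1}(F^j_t(v))$ sends $\PP_{n+j}$ properly onto $A$, and $\PP_{m+j}$ into $A'$. Its dilatation is bounded independently of $j$, since the nest is strict. Its degree is $d_j$, because it is injective on each equipotential side and $\PP_{n+j}$ has as many corners as $P_{n+j}(v)$. So the annulus between $\PP_{n+j}$ and $\PP_{m+j}$ has modulus at least $\mathrm{const}/d_j$, and the fiber is a point.

For a nest of period $p$, fix a large $n$ and put
\[
G=F^p,\qquad n_j=n+jp,\qquad V_j=P_{n_j}(v),\qquad\VV_j=\PP_{n_j}.
\]
The maps $G\colon V_1\to V_0$ persist as a quadratic-like family over $\VV_1$. Over $\VV_j$, the subdivision of $V_j$ of depth $n_{j+1}$ is lifted from $V_{j-1}$, so it moves holomorphically and keeps its addresses. This applies in particular to $V_{j+1}=G^{-1}(V_j)$. As a parameter piece is determined by its list,
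\begin{equation}
\label{eq:levels}
\VV_{j+1}=\{t\in\VV_j:\ v\in V_{j+1}\}.
\end{equation}
Thus the fiber is the connectedness locus of the family. The critical point of $G$ and $\partial V_2$ move holomorphically and disjointly over $\VV_1$. If $H_t$ extends this motion, then $t\mapsto H_t^{-1}(v)$ is proper from $\VV_2$ to $V_2$, of degree one by counting corners. So the critical point of $G$ is fixed for exactly one parameter, with multiplicity one.
\end{proof}

\section{Cells around a small copy}
\label{sec:cells}

Fix a periodic nest with fiber $\MM_*$ and a base map in $\MM_*$, and keep the notation of the last proof. Increasing $n$, we may assume that a hybrid conjugacy from $G$ to a quadratic polynomial is defined near $\ovl V_0$. Compose it with the B\"ottcher coordinate. We obtain a map $\tau$ on $\ovl V_0\sm K_*$ with $|\tau|>1$ and $\tau\circ G=\tau^2$.

Cut $V_j\sm\ovl V_{j+1}$ along $\Gamma_{n_{j+1}}\cup\partial E_{n_{j+1}}$. The closures of the parts are the \emph{cells of level $j$}. A cell is either a closed piece of depth $n_{j+1}$, or the closure of the part of a sector of that depth in $E_{n_{j+1}}\sm E_{n_j}$. By its corners we mean those of the piece, or the apex of the sector. Parameter cells are defined in the same way. They are a variant of the decoration tiling in \cite{D2}; what matters here is that they do not touch $\MM_*$.

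\begin{lemma}
\label{lem:cells}
There is a continuous straightening map $\chi$ near $\MM_*$ with the following property. For $t\notin\MM_*$, let $\tau(t)$ be the B\"ottcher coordinate of the critical value of $z^2+\chi(t)$. To each corner $s$ of each $V_j$ one can assign an angle $\theta(s)$, depending only on the patterns, so that
\begin{equation}
\label{eq:cells}
\log|\tau|\asymp2^{-j},\qquad \arg\tau=\theta(s)+O(2^{-j})
\end{equation}
on every cell of level $j$, in either plane, that has a corner descended from $s$. If a corner $s'$ of $V_{j+1}$ descends from $s$, then $\theta(s')=\theta(s)+O(2^{-j})$.
\end{lemma}

\begin{proof}
We begin with the dynamical plane. The estimate for $|\tau|$ is clear. Let $z(s)$ be the midpoint of the equipotential arc that cuts off the corner $s$. Join each $z(s)$ with $s$ a corner of $V_0$ to the points $z(s')$ of its descendants of depth $n_1$, along equipotentials and edges that follow the line of descent. On these finitely many paths, and on the cells of level $0$, the function $\log\tau$ has bounded branches. Lifting by $G^j$ divides their oscillation by $2^j$. So it suffices to find $\theta(s)$ with $\arg\tau(z(s))=\theta(s)+O(2^{-j})$ for the corners of $V_j$.

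If $V_0$ has $\nu$ corners, then $V_j$ has $2^j\nu$. Using only the patterns, number them $s_{j,i}$ in positive order so that $G(s_{j+1,0})=s_{j,0}$. Put $\eps_j=\arg\tau(z(s_{j,0}))$, so that $2\eps_{j+1}=\eps_j$. The map $G^j$ winds the boundary arc from $s_{j,0}$ to $s_{j,i}$ around $K_*$ a total of $i/\nu+O(1)$ times. Hence
\[
\arg\tau(z(s_{j,i}))=\eps_j+\frac{i}{2^j\nu}+O(2^{-j}).
\]
If $s_{j+1,0}$ descends from $s_{j,i_j}$, then $\eps_{j+1}=\eps_j+i_j/(2^j\nu)+O(2^{-j})$. Doubling gives $\eps_j=-2i_j/(2^j\nu)+O(2^{-j})$ modulo $1$. So we may take $\theta(s_{j,i})=(i-2i_j)/(2^j\nu)$.

We turn to the parameter plane. The boundaries of the cells of level $0$ move holomorphically over $\VV_1$, and this motion commutes with $G$ on $\partial V_1$. Extend it to $\ovl V_0\sm V_1$ and lift it by $G$. Over $\VV_j$ we get an equivariant motion $H_t$ of $\ovl V_0\sm V_{j+1}$ that respects cells and addresses. By (\ref{eq:levels}), the formula $u(t)=H_t^{-1}(v)$ defines a continuous map on $\VV_1\sm\MM_*$. By Proposition~\ref{prop:para}, it sends each cell into the cell with the same addresses, and $\partial\VV_j$ onto $\partial V_j$ for $j\ge2$. It remains to arrange that $\tau(t)=\tau(u(t))$.

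Choose $r>1$ and $l$ so that the annulus $\{r\le|\tau|\le r^2\}$ lies in $V_1\sm\ovl V_l$. Its motion is a tubing over $\VV_l$; let $\chi$ be the associated straightening. For $t\in\VV_l\sm\MM_*$ some $G^i(v)$ lies in the moving annulus, and then $\tau(t)^{2^i}=\tau(u(t))^{2^i}$. So the continuous function $\tau(t)/\tau(u(t))$ has its values in the roots of unity. It is constant, since $\VV_l\sm\MM_*$ is connected.

To evaluate it, take $j>l$ and $t\in\partial\VV_j$ such that $u(t)$ maximizes $|\tau|$ on $\ovl V_j\sm K_*$. Then $H_t$ is defined on the whole annulus $\{|\tau(u(t))|\le|\tau|\le r^2\}$. On its image, $\tau\circ H_t^{-1}$ and the B\"ottcher coordinate of the straightened map satisfy the same functional equation and agree near the outer boundary. Hence they agree at $v$, and the constant is $1$.
\end{proof}

Now consider corresponding periodic nests in the two families, with the same $n$. We may compare the two parameter planes, or the dynamical planes of two base maps with the same straightening.

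\begin{corollary}
\label{cor:cells}
Let $z_k$ and $z_k'$ be points in the two planes, and let $j_k\to\infty$. Suppose that both lie in cells of levels between $j_k$ and $j_k+2$, and that these cells have corners descended from corners of $V_{j_k}$ with the same address. Then the distance between the images of $z_k$ and $z'_k$ under straightening tends to $0$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:cells}, the two values of $\tau$ tend to the unit circle and stay at bounded hyperbolic distance in its exterior. So the two images stay at bounded hyperbolic distance in the complement of $\MM$, or of the common filled Julia set, and approach its boundary. Now apply the Koebe theorem.
\end{proof}

\section{Proof of the mating theorem}
\label{sec:proof}

\subsection*{Construction of $\mu$}
Objects in $\Omega$ carry a prime. On fibers that are points, $\mu$ is given by the correspondence of nests. On a copy $\MM_*$ we put $\mu=(\chi')^{-1}\circ\chi$.

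Distinct nests have disjoint fibers, except at vertices. When a corner of type $2$ or $3$ is subdivided, two new vertices appear in $W$, namely the ends of a leaf, and one appears in $\Omega$. By (\ref{eq:rule}), the three nests at the former correspond to the three nests at the latter. So $\mu$ maps $\ovl W\sm\UU$ onto $\ovl\Omega\sm\UU'$, and it identifies only the two ends of each leaf.

We map each sector of type $1$, with its apex and boundary rays, to the sector with the same address, preserving B\"ottcher coordinates. This defines $\mu$ on all of $X$.

The sectors of types $2$ and $3$ in $W$ lie over the intervals $I\subset[0,1/2]$ obtained by repeated trisection. In each component of $\UU'$ we also use angle and potential$/2\pi$ as coordinates, as provided by (F2). The sector with the same address as $I$ lies over a dyadic interval $I'$. By (\ref{eq:rule}), the outer thirds of $I$ correspond to the halves of $I'$. The middle third corresponds to a whole new component, attached at the landing point of the middle ray of $I'$.

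Let $\Delta(I)$ and $\Delta(I')$ be the half-discs over these intervals, including their semicircles. There are two exceptions: in depth $0$ we take the entire sectors, and if $I$ is a middle third, then $\Delta(I')$ is the entire component. Remove from $\Delta(I)$ the half-discs over the three thirds of $I$, and call the closure of the rest the \emph{tile} $T(I)$. Define $T(I')$ in the same way, using the two halves of $I'$. Tiles approach potential $0$ only non-tangentially, so by Lindel\"of's theorem they leave $\UU$ or $\UU'$ only at vertices. Thus $T(I)$ is a quadrilateral, while $T(I')$ is a triangle or, for a middle third, a bigon.

We map $T(I)$ onto $T(I')$ by collapsing those sides that are leaves, by similarities on the other sides, and by a homeomorphism in the interior. These maps agree on common sides and with the values at vertices. The map $\mu$ is now defined and surjective. It identifies exactly the points of each leaf, and statement (3) holds.

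\subsection*{Continuity}
A closed piece meets its sector over $I$ in a box of height $2|I|$, and its sector over $I'$ in a box of height $|I'|$. Replace these boxes by $\Delta(I)$ or $\Delta(I')$, and call the result the \emph{reduced piece} $\PP^\flat$. For corresponding nests,
\begin{equation}
\label{eq:reduced}
\PP_n^\flat\subset\ovl{\PP_n},\qquad \mu(\PP_n^\flat)=(\PP_n')^\flat\subset\ovl{\PP'_{n-1}} .
\end{equation}
For each $n$ the set $\ovl W$ is covered by the reduced pieces of depth $n$, the tiles of smaller depth, and $\EE_n\cap X$.

Let $a_k\to a$. It suffices to find a subsequence along which $\mu(a_k)\to\mu(a)$.

\subsection*{Case 1}
Infinitely many $a_k$ lie in one tile or in one set $\EE_n\cap X$. These sets are compact, and $\mu$ is continuous on each of them.

\medskip
If this does not happen, a diagonal argument gives a subsequence and a nest with $a_k\in\PP_n^\flat$ for $k\ge n$. By (\ref{eq:reduced}), $a$ lies in its fiber, and all limit points of $\mu(a_k)$ lie in the corresponding fiber.

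\subsection*{Case 2}
The fiber is a point, or it is a copy containing infinitely many $a_k$. Then the claim follows from Proposition~\ref{prop:parafibers}.

\subsection*{Case 3}
The fiber is a copy $\MM_*$, and no $a_k$ lies in it. Let $j=j_k$ be maximal with $a_k\in\VV_j^\flat$; then $j_k\to\infty$.

The base $J$ of a box of $\VV_{i+1}$ lies in the base $I$ of a box of $\VV_i$. Its distance to the ends of $I$ is at least $|J|$, and $|I|\ge9|J|$ because $p\ge2$. So this box lies in $\Delta(I)$, and $\ovl{\VV_{i+1}}\subset\VV_i^\flat$. The same holds in $\Omega$, where boxes in newly created components need no check.

Consequently $a_k\in\ovl{\VV_j}\sm\ovl{\VV_{j+2}}$. Moreover, $\ovl{\VV'_{j+2}}$ lies in $\mu(\VV^\flat_{j+1})$ and contains no vertex of $\GG'_{n_{j+1}}$, so its full preimage lies in $\VV_{j+1}^\flat$. With (\ref{eq:reduced}) this gives $\mu(a_k)\in\ovl{\VV'_{j-1}}\sm\ovl{\VV'_{j+2}}$.

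By construction, $a_k$ and $\mu(a_k)$ lie in corresponding fibers, or in closed sectors with the same address. Hence they lie in cells of levels $j-1$, $j$ or $j+1$ that have corners with a common ancestor of depth $n_{j-1}$. Corollary~\ref{cor:cells} gives $\chi'(\mu(a_k))-\chi(a_k)\to0$. So every limit point $\lambda\in\MM'_*$ of $\mu(a_k)$ satisfies $\chi'(\lambda)=\chi(a)$, which means $\lambda=\mu(a)$.

Thus $\mu$ is continuous. As $\ovl W$ is compact, $\mu$ is a quotient map, and (1) is proved.

\subsection*{The dynamical planes}
Let $a\in X\sm\{2i\}$ and $N=N_{\mu(a)}$. Suppose first that $a$ satisfies (\ref{eq:assume}); then so does $\mu(a)$.

Let $\widetilde F\colon S\to S$ be the formal mating: the planes of $f_a$ and $g$ are glued along their circles at infinity, with angle $x$ glued to $-x$. The rays of angles $0$ and $1/2$ in both planes close up to an arc $L$. We call the components of $\widetilde F^{-n}(L)$ the \emph{ray classes} of depth $n$. Their traces on $K(f_a)$ are the classes generated by paired rays.

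Let $\widetilde\Gamma_0$ be the union of $L$ and the closed fixed internal rays of the three fixed critical points. Let $\widetilde E_0$ consist of discs around these points, of the same potentials as those of $E_0$ for $N$. Define $\widetilde\Gamma_n$ and $\widetilde E_n$ by pulling back. A face of $\widetilde\Gamma_n$ is a face of $f_a$ with a disc attached at each corner of type $2$ or $3$, so we may identify the two.

We claim that for $n\ge1$ there are continuous surjections $h_n\colon S\to\Chat$ such that:
\begin{itemize}
\item $h_n$ collapses each ray class of depth $n$ and is an orientation preserving homeomorphism elsewhere;
\item $h_n$ maps $\widetilde\Gamma_n$ onto $\Gamma_n$ and maps $\widetilde E_n$ conformally onto $E_n$, and on these sets $h_n\circ\widetilde F=N\circ h_n$ and $h_{n+1}=h_n$.
\end{itemize}
The map $h_1$ exists by the description of $\Gamma_1$ in Section~\ref{sec:addresses}. (For $a=3/2$ the two new ray classes are joined at $c$, and so are the two tripods.)

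Given $h_n$, we may assume that it matches the free critical values. If $v\in\Gamma_n$, it does so by the definition of $\mu$, since in the proof of Proposition~\ref{prop:para} the position of $t$ on $\YY$ is that of $v$ on $Y^*$. Otherwise the critical values lie in pieces with the same list, and we adjust $h_n$ inside that piece. On corresponding faces of depth $n$, the maps $\widetilde F$ and $N$ have the same degree, as one sees on the boundary, and they are branched at most over $v$. So $h_n$ lifts on each face with the given boundary values. These lifts form $h_{n+1}$.

On the basin of $0$ the maps $h_n$ stabilize, and they define $\varphi$ there. They also induce a bijection of nests that commutes with the dynamics and defines $\varphi$ on all fibers that are points. If $f_a$ is renormalizable, then $N$ has the same straightening, and we let $\varphi$ on $K_*$ be the hybrid conjugacy. We carry it to the fiber of $c$ by $f_a^{p-1}$ and $N^{p-1}$, and from there to the other non-trivial fibers by univalent pullbacks. By Proposition~\ref{prop:dynfibers}, $\varphi$ is a semiconjugacy with the image and the identifications stated in (2). It is conformal in the interior, because a bounded Fatou component outside the basin of $0$ lies in a fiber.

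Continuity follows from the same three cases as before. The map $\varphi$ is continuous on each $E_n\cap K(f_a)$ and on each fiber. It sends the part of $K(f_a)$ in a closed piece or cell into the corresponding piece or cell. So only sequences tending to a non-trivial fiber from outside remain. The conformal maps just used reduce this to the fiber $K_*$, where Corollary~\ref{cor:cells} applies.

If $a$ does not satisfy (\ref{eq:assume}), then $v$ lies in the basin of $0$, and $f_a$ and $N$ are hyperbolic. Choose $a_k\to a$ in $W\cap\bigcup\GG_n$, with semiconjugacies $\varphi_k$. The Julia sets move holomorphically near $a$ and near $\mu(a)$. The map $\varphi_k$ sends each vertex to the end of a chain of internal rays in the basins of $r_2$ and $r_3$, and this chain is prescribed by $g$. The chains avoid the free critical orbit, so their ends follow the motion. As vertices are dense, the motions carry all $\varphi_k$ to a single map $\varphi$ on $J(f_a)$.

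The bounded Fatou components of $f_{a_k}$ are Jordan domains whose boundaries converge uniformly. By the maximum principle, on each of them the $\varphi_k$ converge to a conformal map with boundary values $\varphi$. This extension of $\varphi$ is continuous, since by hyperbolicity only finitely many Fatou components of $f_a$ or $N$ exceed any given diameter. It has the required properties.

Finally, suppose that $K(f_a)$ is locally connected. As in \cite{AR}, $N$ is a \emph{conformal mating} if there are continuous semiconjugacies from $K(f_a)$ and $K(g)$, conformal in the interiors, whose images cover the sphere and which identify exactly the ray equivalent points. Let $\gamma_a$ and $\gamma_g$ be the Carath\'eodory loops. The formula $\varphi_g(\gamma_g(-x))=\varphi(\gamma_a(x))$ defines a continuous map on $J(g)$.

Using B\"ottcher coordinates and the chains of internal rays, map the bounded Fatou components of $g$ conformally onto the components of the basins of $r_2$ and $r_3$. The latter have locally connected boundaries \cite{R2,WYZ}, so these maps extend to the closures. The extensions agree with $\varphi_g$ at the iterated preimages of $0$, hence on the whole boundaries. By uniform continuity on $J(g)$, small components have small images. Thus $\varphi_g$ is continuous on $K(g)$, and the pair $\varphi,\varphi_g$ is a conformal mating. The Main Theorem is proved.\qed

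\section{Gluing along all rays}
\label{sec:rays}

Let $\Sigma$ be the half-strip $0\le x\le1/2$, $y\ge0$, with a point at infinity added. Let $K^+$ be $\Sigma$ with the semicircles over all middle thirds collapsed. This is the pinched disc model of one of the two halves into which $0$ divides $K(g)$, cut open along its fixed internal ray. We identify the two by the same maps of tiles as in Section~\ref{sec:proof}. Then $\mu$ sends each Fatou component in $K^+$ to the corresponding capture component, preserving B\"ottcher coordinates.

\begin{theorem}
The parametrization of $\ovl W\sm X$ by $(x,y)$ extends continuously to $\Sigma$ if and only if MLC holds. In that case $\mu$ induces a homeomorphism onto $\ovl\Omega$ from the space obtained by gluing $X$ to $K^+$ along all rays.
\end{theorem}

\begin{proof}
Assume MLC, and let $a_k$ be escaping parameters with coordinates tending to $(x,0)$. If $x$ is an end of one of the intervals $I$, then $a_k$ tends to the vertex at that angle, because vertex nests shrink. Otherwise $x$ is interior to one interval $I_n$ of each depth, and $a_k\in\Delta(I_n)$ for large $k$. The pieces with the corners $I_n$ form a nest, and we may suppose that its fiber is a copy $\MM_*$. By Lemma~\ref{lem:cells}, $\tau(a_k)$ tends to the point of the unit circle with argument $\lim_j\theta(I_{n_j})$. By MLC, $\chi(a_k)$ converges to a point that depends only on $x$. As $\chi$ is injective on $\MM_*$, the same is true of $a_k$.

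Conversely, suppose that the extension exists. The landing points then form a locally connected continuum that is the boundary of one of its complementary domains. Every subcontinuum of such a set is locally connected \cite[Chapters V and VI]{Wh}. The domain $W$ contains a copy of $\MM$ \cite{R1}, and the boundary of this copy lies in the boundary of the escape locus. So $\partial\MM$, and hence $\MM$, is locally connected.

When the extension exists, $\ovl W$ is the quotient of $X\sqcup\Sigma$ that glues each $(x,0)$ to its landing point. Collapsing the leaves and applying the Main Theorem gives the last statement.
\end{proof}

\end{document}
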